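\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Ground State Energy of the Polaron to Within\\ Nine Phonons at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pekar's approximation gives the upper bound $-c_P\alpha^2$ for the
ground state energy $E_0$ of the Fr\"ohlich polaron. We prove that
$E_0\geq -c_P\alpha^2-9$ for every coupling constant $\alpha>0$. The
best explicit error term so far, due to Lieb and Thomas, grows like
$\alpha^{9/5}$. The true error is known to approach a constant, about
$2.8$, but that result gives no estimate at any specified coupling. Our
proof follows the entropy of the electron's position, conditioned on
the past. It uses neither uniqueness nor nondegeneracy of Pekar's
minimizer, and it also gives a bounded error for power law interactions
in any dimension, including the two-dimensional polaron.
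\end{abstract}

An electron in an ionic crystal polarizes its surroundings and is then
attracted by the polarization. Fr\"ohlich's model \cite{HF} describes
this by a quantized field of phonons, all of the same frequency, and a
single coupling constant $\alpha$. When $\alpha$ is large the field is
nearly classical, and Pekar \cite{P} computed the energy by treating it
as exactly classical. Our subject is the size of the resulting error.

With the phonon energy as the unit, and in infinite volume, the
Hamiltonian is
\begin{equation}\label{H}
H=p^2+\int a_k^*a_k\,dk+\Big(\frac{\alpha}{2\pi^2}\Big)^{1/2}
\int\big(a_ke^{ik\cdot x}+a_k^*e^{-ik\cdot x}\big)\frac{dk}{|k|},
\end{equation}
understood as a quadratic form. Here $x\in\mathbb R^3$, $p=-i\nabla$ and
$[a_k,a_{k'}^*]=\delta(k-k')$. Let $E_0(\alpha)$ be the bottom of its
spectrum. A product of an electronic wave function $\sqrt\rho$ and the
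best coherent state of the field has energy $I(\rho)-\alpha D(\rho)$,
where
\begin{equation}\label{Pekar}
I(\rho)=\int|\nabla\sqrt\rho|^2dx,\qquad
D(\rho)=\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\end{equation}
The minimum over probability densities $\rho$ is the Pekar energy
$E_P(\alpha)=-c_P\alpha^2$, an upper bound for $E_0(\alpha)$.
Numerically $c_P=0.1085\ldots$ \cite{M}. We shall need only the bound
$c_P\geq1/3\pi$, which comes from a Gaussian $\rho$.

{\it How far below $E_P(\alpha)$ can the true energy lie?} We prove that
{\it for every $\alpha>0$,}
\begin{equation}\label{main}
-c_P\alpha^2-9\ \leq\ E_0(\alpha)\ \leq\ -c_P\alpha^2 .
\end{equation}

The earlier lower bounds are of two kinds. Those of the first kind have
explicit constants. Lieb and Yamazaki \cite{LY} found one of the right
order in $\alpha$, and Bley and Thomas \cite{BT} improved it to
$-\alpha-\alpha^2/4$. These hold for all $\alpha$ but miss the
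coefficient $c_P$. That $c_P$ is the correct coefficient was proved by
Donsker and Varadhan \cite{DV}, without a rate. Lieb and Thomas
\cite{LT} then obtained
\begin{equation}\label{LT}
E_0(\alpha)\geq E_P(\alpha)-2.337\,\alpha^{9/5}-o(\alpha^{9/5}).
\end{equation}
To our knowledge this has remained the best lower bound with the right
leading term and a numerical constant in the error.

The bounds of the second kind are asymptotic. Following work on bounded
domains \cite{FS} and on the torus \cite{FeS}, Brooks and Seiringer
\cite{BS} proved the lower bound in
\begin{equation}\label{BS}
E_0(\alpha)=E_P(\alpha)-c_Q+O(\alpha^{-s}),\qquad s<1/29 .
\end{equation}
The upper bound is in \cite{MMS}. The constant $c_Q\geq3/2$ is the shift
in the zero-point energy of the field, and its numerical value is
$2.836$ \cite{M}. Higher orders are known for the confined model
\cite{BM}, and excited states are treated in \cite{Mi}. The proof of
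(\ref{BS}) relies on the uniqueness \cite{L} and nondegeneracy
\cite{Le} of Pekar's minimizer. It does not say how large $\alpha$ has
to be. Thus it shows that $E_P-E_0$ is bounded, but gives no value for
the bound.

Inequality (\ref{main}) supplies such a value. It is better than the
bound of \cite{BT} for $\alpha\geq5.2$, and it determines $E_0$ to one
per cent for $\alpha\geq93$, where the error term in (\ref{LT}) is still
several times the main term. It does not replace (\ref{BS}) as a
statement about the limit $\alpha\to\infty$. Indeed, (\ref{BS}) shows
that the order of our error is optimal, and that the number $9$ cannot be
lowered below $c_Q$. We have not found the best constant.

The idea of the proof is this. Pekar's inequality,
$\alpha D(\rho)\leq I(\rho)+c_P\alpha^2$, holds for every probability
density, so we may choose the density to which it is applied. The
electron's density in a low energy state is a poor choice, because the
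polaron as a whole can be anywhere. We use instead the distribution of
the electron {\it given the configuration of the system a short
imaginary time earlier}. This distribution is well localized, and its
Coulomb energy controls the true interaction. The price is that its
$I(\rho)$ can exceed the true kinetic energy. However, the excess is
controlled by the rate at which the entropy of $\rho$ grows, and a
density that is nearly optimal for Pekar's problem cannot have much
entropy. The price, summed over time, is therefore bounded
independently of $\alpha$.

Paying for conditioning with entropy is a familiar device in mean field
theory for spin systems, see Eldan \cite{El}. Entropy and Fisher
information enter the path integral treatments of the polaron in
\cite{DV,MV}. Our formula for the growth of entropy is a conditional
version of de~Bruijn's identity \cite{St}. The argument has five steps.

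$\bullet$ {\bf I.} We keep finitely many phonon modes and move to the
coupling and phonon frequency at which Pekar's error is largest. There
the kinetic and interaction energies are known, and the error is an
integral against a positive spectral measure.

$\bullet$ {\bf II.} We derive a differential inequality for the entropy
of the conditioned electron.

$\bullet$ {\bf III.} We bound the entropy of an arbitrary density by its
variance and its excess Pekar energy.

$\bullet$ {\bf IV.} We integrate the differential inequality against a
weight in time. This gives (\ref{main}).

$\bullet$ {\bf V.} We adapt the proof to the interaction
$|x-y|^{-\theta}$ in $\mathbb R^d$, for $0<\theta<\min(2,d)$, and find
again that $E_P-E_0$ is bounded uniformly in $\alpha$.

We now take these in turn.\\

{\bf I.} Suppose that $E_P(\alpha_0)-E_0(\alpha_0)>C_0>0$ for some
$\alpha_0$. Our aim is to show that $C_0<9$.

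By the commutator estimate of \cite{LY} (see also the erratum to
\cite{LT}), the form (\ref{H}) is continuous in the form norm of
$p^2+\int a_k^*a_k\,dk$. Hence $E_0$ is the infimum of the energy over
states that are smooth and compactly supported in $x$ and contain a
bounded number of phonons, all in some finite dimensional subspace of
$C_c^\infty(\mathbb R^3\setminus\{0\})$. Choose such a state with energy
below $E_P(\alpha_0)-C_0$. After enlarging the subspace we may give it
an orthonormal basis $f_1,\dots,f_n$ with $f_j(-k)=\overline{f_j(k)}$.
Let $a_j$ be the corresponding annihilation operators, and put
\[
q_j=a_j+a_j^*,\qquad N=\sum_ja_j^*a_j,\qquad
b_j(x)=(2\pi^2)^{-1/2}\int f_j(k)e^{ik\cdot x}\frac{dk}{|k|}.
\]
The $b_j$ are real Schwartz functions, and we regard $q$ and $b$ as
vectors in $\mathbb R^n$. Bessel's inequality gives
\begin{equation}\label{Bessel}
\Big|\int\rho\,b\,dx\Big|^2\leq D(\rho).
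\end{equation}

With $V(x)=\varepsilon(1+x^2)$, consider the family
\begin{equation}\label{family}
H_{\alpha,\omega}=p^2+V(x)+\omega N+\sqrt{\alpha\omega}\;q\cdot b(x),
\qquad\alpha,\omega>0 .
\end{equation}
We use the representation on $L^2(\mathbb R^{3+n})$ in which
$a_j=q_j/2+\partial/\partial q_j$, so that $N=-\Delta_q+q^2/4-n/2$. The
lowest eigenvalue $E(\alpha,\omega)$ is simple and isolated, and so it
depends smoothly on the parameters. Pekar's error, in units of the
phonon energy, is measured by
\begin{equation}\label{Fdef}
F(\alpha,\omega)=\frac{-c_P\alpha^2-E(\alpha,\omega)}{\omega}.
\end{equation}
We fix $\varepsilon>0$ so small that $F(\alpha_0,1)>C_0$.

The function $F$ attains its maximum. To see this, note the two bounds
\begin{equation}\label{compact}
\omega F\leq\alpha\sup_x|b(x)|^2-c_P\alpha^2-\varepsilon,
\qquad F\leq\frac n2-\frac\varepsilon\omega .
\end{equation}
The first comes from completing the square in the $a_j$. For the second,
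drop $-\omega\Delta_q$ and fix $q$. An electron with density $\rho$ then
has energy at least
$I(\rho)-\alpha|\int\rho b|^2+\varepsilon-n\omega/2$, and (\ref{Bessel})
applies. By (\ref{compact}), the set where $F\geq C_0$ is a compact
subset of $(0,\infty)^2$.

From now on $(\alpha,\omega)$ is a point where $F$ is maximal, and $F$
denotes the maximum, so that $F>C_0$. Write $\langle\cdot\rangle$ for
the ground state expectation, and let
\[
\tau=c_P\alpha^2,\qquad B=\sqrt{\alpha\omega}\,b,\qquad
T=\langle p^2\rangle,\qquad W=-\tfrac12\langle q\cdot B\rangle .
\]
Both partial derivatives of (\ref{Fdef}) vanish at this point. By the
Feynman--Hellmann formula, this says that $W=2\tau$ and
$\omega F=W-\omega\langle N\rangle$. Comparing $E=-\tau-\omega F$ with
$E=T+\langle V\rangle+\omega\langle N\rangle-2W$, we find
$T+\langle V\rangle=W-\tau$.

Now divide the Hamiltonian by $\omega$ and take $\sqrt\omega\,x$ as the
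new coordinate. This replaces $\omega$ by $1$ and $\alpha$ by
$\alpha/\sqrt\omega$. It divides $\tau$, $T$ and $W$ by $\omega$, and it
preserves $F$ and the inequality (\ref{Bessel}) for the rescaled $b$. We
may therefore assume that $\omega=1$, and we have
\begin{equation}\label{critical}
W=2\tau,\qquad T\leq\tau,\qquad F=W-\langle N\rangle,\qquad
\Big|\int\rho B\Big|^2\leq\alpha D(\rho).
\end{equation}

Let $\widetilde H=H_{\alpha,1}-E$, let $z=(x,q)$, and let $\Psi(z)$ be
the normalized ground state. The operator $\widetilde H$ is a harmonic
oscillator plus the term $q\cdot B(x)$, whose derivatives of all orders
grow at most linearly. By elliptic regularity, the intersection of the
domains of its powers is the Schwartz space. Hence $\Psi$ and the kernel
of $e^{-t\widetilde H}$ are Schwartz functions, the kernel depending
smoothly on $t>0$. Both are strictly positive, by the Feynman--Kac
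formula.

Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Psi^2dz)$, with a sum
over components for vector valued functions. On this space
$L=\Psi^{-1}\widetilde H\Psi$ has the form
$(f,Lf)=\|\nabla f\|^2$. Since $[\widetilde H,a_j]=-a_j-B_j$, the
functions $u_j=-\Psi^{-1}a_j\Psi$ satisfy the pull-through formula
\begin{equation}\label{pull}
u=(L+1)^{-1}B .
\end{equation}
Let $\mu$ be the spectral measure of $L$ for $B$, so that
$(B,f(L)B)=\int f\,d\mu$. It is a finite positive measure on
$[0,\infty)$. As $W=(B,u)$ and $\langle N\rangle=\|u\|^2$,
(\ref{critical}) becomes
\begin{equation}\label{spectral}
2\tau=\int\frac{\mu(d\lambda)}{\lambda+1},\qquad
F=\int\frac{\lambda}{(\lambda+1)^2}\,\mu(d\lambda).
\end{equation}
The first integral is of order $\alpha^2$. We have to show that the
second is less than $9$.\\

{\bf II.} For $t>0$, define a probability density for a pair of
configurations $z'$ and $z=(x,q)$ by
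\begin{equation}\label{P}
P_t(z',z)=\Psi(z')\,e^{-t\widetilde H/2}(z',z)\,\Psi(z),
\end{equation}
and write $\langle\cdot\rangle_t$ for its expectation. Both marginals
equal $\Psi^2$, and the conditional expectation of $f(z)$ given $z'$ is
$(e^{-tL/2}f)(z')$. With gradients taken in $z$, we have
\begin{equation}\label{FP}
\partial_tP_t=\tfrac12\nabla\cdot(\nabla P_t-\beta P_t),\qquad
\beta=2\nabla\ln\Psi .
\end{equation}
The two parts of $\beta=(\beta_x,\beta_q)$ satisfy $\|\beta_x\|^2=4T$
and $\beta_q=-q-2u$.

We shall apply Pekar's inequality to the conditional density of $x$,
given $z'$ and $q$:
\[
\rho(x)=P_t(z',x,q)/\bar P_t(z',q),\qquad \bar P_t=\int P_t\,dx .
\]
For any probability density, let $S(\rho)=-\int\rho\ln\rho$ be its
entropy, let $M(\rho)=\min_y\int|x-y|^2\rho\,dx$ be its variance, and let
\begin{equation}\label{sigma}
\sigma(\rho)=I(\rho)-\alpha D(\rho)+\tau\ \geq0
\end{equation}
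be its excess Pekar energy. The averages of these functionals over $z'$
and $q$ will be called $I_t$, $D_t$, $S_t$, $M_t$ and $\sigma_t$.

Dropping the conditioning on $q$ can only decrease the mean square of a
conditional expectation. Together with (\ref{critical}), this gives
\begin{equation}\label{Dt}
\alpha D_t\geq\Big\langle\Big|\int\rho B\Big|^2\Big\rangle_t
\geq\|e^{-tL/2}B\|^2=\int e^{-\lambda t}\mu(d\lambda).
\end{equation}
For the same reason,
\begin{equation}\label{Mt}
M_t\leq\|x\|^2-\|e^{-tL/2}x\|^2\leq t\,(x,Lx)=3t .
\end{equation}

Next we differentiate the entropy
$S_t=-\int P_t\ln P_t+\int\bar P_t\ln\bar P_t$. By Taylor's formula to
second order, a positive Schwartz function $f$ obeys
$|\nabla f|\leq g\sqrt f$ with $g$ rapidly decreasing. The same bound
holds for $\partial_tP_t$ and $\partial_t\bar P_t$, locally uniformly in
$t>0$. Consequently $\ln P_t$, $\ln\bar P_t$, their first derivatives
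and $\beta$ are all square integrable with respect to $P_t$. These facts
justify differentiating under the integral and integrating by parts.
From (\ref{FP}),
\begin{equation}\label{Sdot}
\frac{dS_t}{dt}=-\int\partial_tP_t\,\ln\rho
=\tfrac12\big\langle(\nabla\ln P_t-\beta)\cdot\nabla\ln\rho\big\rangle_t .
\end{equation}

Consider first the $x$-derivatives. Here
$\nabla_x\ln\rho=\nabla_x\ln P_t$, and the mean square of this vector is
$4I_t$. Integrating over $z'$ first, we also have
\[
\langle\beta_x\cdot\nabla_x\ln P_t\rangle_t
=\int\beta_x\cdot\nabla_x\Psi^2\,dz=4T .
\]
So the $x$-derivatives contribute exactly $2(I_t-T)$ to (\ref{Sdot}).

For the $q$-derivatives, put $\xi=\nabla_q\ln\rho$, so that
\[
\nabla_q\ln P_t-\beta_q=\xi+2u(z)+\big(\nabla_q\ln\bar P_t+q\big).
\]
Since $\int\rho\,\xi\,dx=0$, the vector $\xi$ is orthogonal to every
function of $(z',q)$. We may thus replace the last bracket by
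$-2(e^{-tL/2}u)(z')$. With $v=u(z)-(e^{-tL/2}u)(z')$, the contribution
to (\ref{Sdot}) is
$\frac12\langle\xi^2+2\xi\cdot v\rangle_t\geq-\frac12\langle v^2\rangle_t$.
By (\ref{pull}),
\begin{equation}\label{J}
J_t\equiv\langle v^2\rangle_t=\|u\|^2-\|e^{-tL/2}u\|^2
=\int\frac{1-e^{-\lambda t}}{(\lambda+1)^2}\,\mu(d\lambda).
\end{equation}
Recalling that $T\leq\tau$, we obtain
\begin{equation}\label{production}
\frac{dS_t}{dt}\geq2(I_t-\tau)-\tfrac12J_t .
\end{equation}
Note that the number of modes has disappeared.

The entropy tends to $-\infty$ as $t\to0$, so we cannot simply integrate
(\ref{production}). We pass to a function of the entropy that is bounded
below. Put
\[
X_t=S_t-\frac32\ln\frac{3\pi e}{2\tau},\qquad y=\sqrt{I_t/\tau}.
\]
Stam's inequality \cite{St} states that
$S(\rho)\geq\frac32\ln(3\pi e/2I(\rho))$. (It is the logarithmic Sobolev
inequality \cite[Theorem 8.14]{LL}, optimized over scale.) Applied to a
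dilate of $\rho$, (\ref{sigma}) gives
$y^{-2}I(\rho)-y^{-1}\alpha D(\rho)\geq-\tau$. We average both
inequalities, using Jensen's inequality for the first, and find
\begin{equation}\label{Stam}
y\geq e^{-X_t/3},\qquad \alpha D_t\leq2\tau y .
\end{equation}
Now define the positive, continuously differentiable function
\begin{equation}\label{Lambda}
\Lambda(X)=\begin{cases}3\ln(1+e^{X/3}),&X<0,\\[2pt]
3\ln2+X/2,&X\geq0,\end{cases}
\end{equation}
for which $0<\Lambda'\leq\frac12$. If $X_t<0$, then (\ref{Stam}) gives
$y>1$ and $\Lambda'(X_t)\geq1/(1+y)$, and therefore
\[
2\Lambda'(X_t)(I_t-\tau)\geq2\tau(y-1)\geq\alpha D_t-2\tau .
\]
If $X_t\geq0$, then
\[
2\Lambda'(X_t)(I_t-\tau)=I_t-\tau=\alpha D_t-2\tau+\sigma_t .
\]
Let $\sigma_t^+$ equal $\sigma_t$ when $X_t\geq0$, and zero otherwise.
Combining the two cases with (\ref{production}), and then using
(\ref{spectral}), (\ref{Dt}) and (\ref{J}), we arrive at
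\begin{equation}\label{ODE}
\frac{d}{dt}\Lambda(X_t)\geq\int\varphi_\lambda(t)\,\mu(d\lambda)+\sigma_t^+,
\end{equation}
where
\begin{equation}\label{phi}
\varphi_\lambda(t)=e^{-\lambda t}-\frac1{\lambda+1}
-\frac{1-e^{-\lambda t}}{4(\lambda+1)^2}.
\end{equation}

\medskip
{\bf III.} We now need an upper bound on the entropy. We claim that every
probability density on $\mathbb R^3$ with finite $I$ and $M$ satisfies
\begin{equation}\label{entropy}
S(\rho)-\frac32\ln\frac{3\pi e}{2\tau}\leq
3\ln\Big[c_1\Big(\sqrt\kappa+\sqrt{\sigma(\rho)M(\rho)}\Big)\Big],
\end{equation}
with the constants
\begin{equation}\label{constants}
c_1=\Big(\frac{8e}{27\pi^{1/3}}\Big)^{1/2}=0.7415\ldots,\qquad
\kappa=\frac{3\pi}2-\sqrt{\frac{3\pi}2}+1=(1.8819\ldots)^2 .
\end{equation}

Translate the mean of $\rho$ to the origin, and let $r=|x|$. Symmetric
decreasing rearrangement preserves $S$. It does not increase $I$ or
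$\int r^2\rho$, and it does not decrease $D$ \cite{L,LL}. So we may
assume that $\rho$ is symmetric decreasing and $M=\int r^2\rho$.

We split off the outer part of $\rho$, as in the usual proofs of binding
inequalities \cite{Li}. For $R>0$, let
\[
h=\frac{r^2}{R^2+r^2},\qquad\eta=\int\rho h\in(0,1).
\]
The IMS localization formula and Newton's theorem give, respectively,
\begin{align}
I(\rho)&=I(\rho(1-h))+I(\rho h)-R^{-2}\int\rho(1-h)^2,\label{IMS}\\
D(\rho)&\leq D(\rho(1-h))+(2-\eta)\int\frac{\rho h}{r}.\label{Newton}
\end{align}
For (\ref{Newton}), observe that $D(\rho)-D(\rho(1-h))$ is the Coulomb
interaction of $\rho h$ with the radial density $\rho(2-h)$, whose mass
is $2-\eta$. The last term of (\ref{IMS}) is at least $-(1-\eta)/R^2$.

The inner part has mass $1-\eta$, and so, by scaling,
\begin{equation}\label{inner}
I(\rho(1-h))-\alpha D(\rho(1-h))\geq-\tau(1-\eta)^3 .
\end{equation}
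For the outer part we use the hydrogenic inequality
\begin{equation}\label{hydrogen}
p^2+\frac{l(l+1)}{r^2}-\frac Zr\geq-\frac{Z^2}{4(l+1)^2}.
\end{equation}
This holds for all real $l\geq0$ and $Z>0$, as one sees by expanding
$\int|\nabla\psi-(l/r-c)\psi\,x/r|^2$ with $c=Z/(2l+2)$. We apply it to
$\psi=\sqrt{\rho h}$ with $Z=(2-\eta)\alpha$, noting that
$\int\rho h/r^2=(1-\eta)/R^2$. Altogether,
\begin{equation}\label{split}
\sigma(\rho)\geq\tau\big[1-(1-\eta)^3\big]
-\frac{\alpha^2\eta(2-\eta)^2}{4(l+1)^2}
-\frac{(1-\eta)\big[(l+1)^2-l\big]}{R^2}.
\end{equation}

Choose $l$ so that
\[
(l+1)^2=\frac{3\pi}{4}\,\frac{2-\eta}{1-\eta}.
\]
The first term in (\ref{split}) equals
$\tau\eta+\tau\eta(1-\eta)(2-\eta)$. The second is
$-(\alpha^2/3\pi)\eta(1-\eta)(2-\eta)$. Since $\tau\geq\alpha^2/3\pi$,
their sum is at least $\tau\eta$. As for the third, we have
$l\geq l_0\equiv\sqrt{3\pi/2}-1$ and $l_0<3\pi/4$. Its numerator is
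therefore at most
\[
\frac{3\pi}2-\frac{3\pi}4\eta-(1-\eta)l_0\leq\frac{3\pi}2-l_0=\kappa .
\]
We have shown that, for every $R>0$,
\begin{equation}\label{tail}
\tau\eta\leq\sigma(\rho)+\kappa/R^2 .
\end{equation}

By the Schwarz inequality,
$(\int r\rho)^2\leq(\int h\rho)(\int r^2\rho/h)=\eta\,(R^2+M)$. Inserting
(\ref{tail}) and optimizing over $R$, we get
\begin{equation}\label{moment}
\sqrt\tau\int r\rho\leq\sqrt\kappa+\sqrt{\sigma(\rho)M(\rho)} .
\end{equation}
Among densities with a given value of $\int r\rho$, the exponential one
has the largest entropy. That is,
$S(\rho)\leq\ln(8\pi e^3/27)+3\ln\int r\rho$. With (\ref{moment}), this
proves (\ref{entropy}).

We apply (\ref{entropy}) to the conditional density of step II and
average over $z'$ and $q$. By Jensen's inequality, the Schwarz
inequality and (\ref{Mt}),
\[
X_t\leq3\ln\big[c_1\big(\sqrt\kappa+\sqrt{3t\sigma_t}\,\big)\big].
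\]
It follows that
\[
\Lambda(X_t)\leq\tfrac32\ln\Big[4c_1\Big(\sqrt\kappa+\sqrt{3t\sigma_t^+}\Big)\Big].
\]
This is true also when $X_t<0$, since then $\Lambda(X_t)<3\ln2$, while
$c_1\sqrt\kappa>1$. Finally we use the tangent line bound
$\ln Y\leq\ln(15/4)+4Y/15-1$. Because $\ln(15c_1)<2.41$ and
$\sqrt\kappa<1.882$, the result is
\begin{equation}\label{Lbound}
\Lambda(X_t)\leq2.87+\tfrac25\sqrt{3t\sigma_t^+}.
\end{equation}

\medskip
{\bf IV.} The excess energy $\sigma_t^+$ appears with a favorable sign in
(\ref{ODE}) and an unfavorable one in (\ref{Lbound}). A weight in time
lets the first absorb the second. Let
\begin{equation}\label{zeta}
\zeta(t)=(1+s)^2e^{-2s},\qquad s=4\max(t-0.33,\,0).
\end{equation}
This function decreases from $1$ to $0$. Elementary integrations give
\begin{equation}\label{moments}
w\equiv\int_0^\infty\zeta\,dt=0.33+\frac5{16}=0.6425,\qquad
\int_0^\infty\frac{t\,\zeta'^2}{\zeta}\,dt=1.32+\frac32=2.82,
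\end{equation}
and
\begin{equation}\label{ell}
\ell(\lambda)\equiv\int_0^\infty|\zeta'(t)|\,e^{-\lambda t}dt
=e^{-0.33\lambda}\,\frac{1+\lambda/16}{(1+\lambda/8)^3}.
\end{equation}

Multiply (\ref{ODE}) by $\zeta$, use (\ref{Lbound}), and complete the
square in $\sqrt{\sigma_t^+}$:
\begin{align*}
\zeta\int\varphi_\lambda\,d\mu
&\leq\frac d{dt}\big[\zeta\Lambda(X_t)\big]+|\zeta'|\Lambda(X_t)-\zeta\sigma_t^+\\
&\leq\frac d{dt}\big[\zeta\Lambda(X_t)\big]+2.87\,|\zeta'|
+\frac3{25}\,\frac{t\,\zeta'^2}{\zeta}.
\end{align*}
Now integrate over $t$. The boundary term at $t=0$ can be dropped,
because $\Lambda>0$. The one at infinity vanishes, because (\ref{Mt})
implies $S_t\leq\frac32\ln(2\pi et)$. As $\varphi_\lambda(t)$ is bounded
and $\mu$ is finite, we may exchange the integrals, and
\begin{equation}\label{upper}
\int\Big(\int_0^\infty\zeta\varphi_\lambda\,dt\Big)\mu(d\lambda)
\leq2.87+\frac3{25}\times2.82=3.2084 .
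\end{equation}

It remains to compare the left side with $F$. The weight was chosen so
that, for all $\lambda\geq0$,
\begin{equation}\label{lower}
\int_0^\infty\zeta\varphi_\lambda\,dt\geq(1-w)\,\frac{\lambda}{(\lambda+1)^2}.
\end{equation}
For $\lambda=0$ both sides vanish. For $\lambda>0$ we have
$\int\zeta e^{-\lambda t}dt=(1-\ell(\lambda))/\lambda$, and hence
\[
(\lambda+1)^2\int_0^\infty\zeta\varphi_\lambda\,dt
=\Big(\lambda^2+2\lambda+\frac54\Big)\frac{1-\ell(\lambda)}{\lambda}
-w\Big(\lambda+\frac54\Big).
\]
Thus (\ref{lower}) is equivalent to
$\ell(\lambda)(1+1.6\lambda+0.8\lambda^2)\leq1+(1.6-w)\lambda$. By
(\ref{ell}), this in turn is equivalent to
\begin{equation}\label{poly}
1+1.6625\lambda+0.9\lambda^2+0.05\lambda^3
\leq e^{0.33\lambda}(1+\lambda/8)^3(1+0.9575\lambda).
\end{equation}
All the Taylor coefficients of $e^{0.33\lambda}(1+\lambda/8)^3$ are
positive, and its series begins with
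$1+0.705\lambda+0.225075\lambda^2$. The right side of (\ref{poly}) is
therefore at least $1+1.6625\lambda+0.9001\lambda^2+0.21\lambda^3$,
which proves (\ref{lower}).

From (\ref{spectral}), (\ref{upper}) and (\ref{lower}) we conclude that
\[
C_0<F\leq\frac{3.2084}{0.3575}<9 .
\]
Since $C_0$ was any positive number smaller than
$E_P(\alpha_0)-E_0(\alpha_0)$, and $\alpha_0$ was arbitrary, we have
\begin{equation}\label{final}
E_0(\alpha)\geq E_P(\alpha)-9\qquad\hbox{for all }\alpha>0 .
\end{equation}
This establishes (\ref{main}).\\

{\bf V.} Finally, let $x\in\mathbb R^d$ and $0<\theta<\min(2,d)$. In
(\ref{H}), replace $(2\pi^2)^{-1/2}|k|^{-1}$ by the multiple of
$|k|^{-(d-\theta)/2}$ for which the kernel of $D$ becomes
$|x-y|^{-\theta}$. The two-dimensional polaron is the case $d=2$,
$\theta=1$. We show that {\it there is a constant $C(d,\theta)$ such
that, for all $\alpha>0$,}
\begin{equation}\label{general}
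0\leq E_P(\alpha)-E_0(\alpha)\leq C(d,\theta).
\end{equation}
Below, $C$ stands for various constants that depend only on $d$ and
$\theta$.

In step I, the commutator estimate still applies because $\theta<2$. We
replace $c_P\alpha^2$ by $\tau=-E_P(\alpha)$, which is a positive
multiple of $\alpha^{2/(2-\theta)}$. This exponent exceeds $1$, so $F$
again attains its maximum. The rescaling to $\omega=1$ now replaces
$\alpha$ by $\alpha\omega^{\theta/2-1}$. At the maximum,
\[
W=\frac{2\tau}{2-\theta},\qquad T\leq T_*\equiv W-\tau=\frac{\theta W}2,
\]
and (\ref{spectral}) holds with $W$ in place of $2\tau$.

In step II, we have $M_t\leq td$, and (\ref{production}) holds with
$T_*$ in place of $\tau$. Put $X_t=S_t-\frac d2\ln(d\pi e/2T_*)$ and
$y=\sqrt{I_t/T_*}$. Then (\ref{Stam}) becomes $y\geq e^{-X_t/d}$ and
$\alpha D_t\leq Wy^\theta$. Define $\Lambda$ by $\Lambda(-\infty)=0$, by
$\Lambda'=\frac12$ for $X\geq0$, and by
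\[
\Lambda'(X)=G(e^{-X/d})\quad\hbox{for }X<0,\qquad
G(y)=\frac{y^\theta-1}{\theta(y^2-1)} .
\]
The function $G$ decreases from $\frac12$ on $y>1$, since $y^\theta$ is
concave in $y^2$. It is $O(y^{\theta-2})$ at infinity, so $\Lambda$ is
well defined. If $X_t<0$, then
\[
2\Lambda'(X_t)(I_t-T_*)\geq W(y^\theta-1)\geq\alpha D_t-W .
\]
If $X_t\geq0$, the left side equals $\alpha D_t-W+\sigma_t$. Hence
(\ref{ODE}) holds exactly as written.

In step III, a symmetric decreasing probability density obeys
$\rho\leq Cr^{-d}$. Its potential is then at most $Cr^{-\theta}$, as one
sees by integrating separately inside and outside the ball of radius
$r/2$ about $x$. This replaces Newton's theorem. The energy of the inner
part is at least $-\tau(1-\eta)$. Dropping $I(\rho h)$, we obtain
\[
\sigma(\rho)\geq\tau\eta-C\alpha\int\rho\,h\,r^{-\theta}-R^{-2}.
\]
Since $h\leq r^2/R^2$, we have
$\alpha hr^{-\theta}\leq C(\tau h)^{1-\theta/2}R^{-\theta}$. Young's
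inequality now gives $\tau\eta\leq2\sigma(\rho)+C/R^2$ in place of
(\ref{tail}). As before, it follows that
$\sqrt\tau\int r\rho\leq C+\sqrt{2\sigma(\rho)M(\rho)}$. Together with
$S(\rho)\leq C+d\ln\int r\rho$, this yields
$\Lambda(X_t)\leq C+C\sqrt{t\sigma_t^+}$.

Step IV, with the same weight $\zeta$, then gives $F\leq C$, and
(\ref{general}) is proved.

\end{document}
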